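\documentclass[a4paper]{article}
\usepackage{amsthm}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{keywords}{Keywords}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\db}{\overline\partial}
\newcommand{\ch}{{\rm ch}}
\newcommand{\tch}{\widetilde{\rm ch}}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\codim}{codim}

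\begin{document}
\title{Chern classes of coherent sheaves\\ in integral Bott-Chern cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chern classes with values in integral Bott-Chern cohomology, hence in integral
Deligne cohomology, are constructed for coherent sheaves on any compact complex
manifold. This solves problems posed by J.~Grivaux \cite{Grivaux} and X.~Wu
\cite{Wu}. The construction extends the multiplicative transgression of
\cite{Berthomieu} to antiholomorphic superconnections.

These classes are shown to be unique, and to satisfy the Riemann-Roch formula
without denominators for closed embeddings.
\begin{keywords} coherent sheaves, multiplicative transgression, differential
characters, Bott-Chern cohomology, Deligne cohomology.
\end{keywords}
\noindent{\textbf{AMS-classification:}} Primary: 32C35, 57R20, secondary: 14C40,
14F43, 53C08.
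\end{abstract}

\section{Introduction:}
On a compact complex manifold $X$ which is not projective, a coherent sheaf may
have no finite resolution by holomorphic vector bundles \cite{Voisin}, so its
Chern classes must be obtained by other means. This was done in singular
cohomology by Atiyah and Hirzebruch \cite{AH}, in Hodge cohomology by O'Brian,
Toledo and Tong \cite{OTT}, in filtered de Rham cohomology by Green \cite{Green},
in rational Deligne cohomology by Grivaux \cite{Grivaux}, in complex Bott-Chern
cohomology by Qiang \cite{Qiang} and by Bismut, Shen and Wei \cite{BSW} (see also
\cite{BR}), and in rational Bott-Chern cohomology by Wu \cite{Wu}.

For vector bundles, all these classes come from a single one, which lies in
Schweitzer's integral Bott-Chern cohomology $H^{p,p}_{\rm BC}(X,\Z)$
\cite{Schweitzer}. For sheaves, the constructions which see the complex structure
have rational or complex coefficients, and torsion is lost. The problem of
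defining classes in integral Deligne cohomology (beyond $c_1$, which comes from
the determinant line bundle) was left open in the introduction of \cite{Grivaux}.
The stronger problem for integral Bott-Chern cohomology was posed in the
introduction of \cite{Wu}, where the computation of the total Chern class of a
sheaf carried by a hypersurface is named as a main obstacle.

Both problems are solved here. Let $K(X)$ be the Grothendieck group of coherent
sheaves. Theorem \ref{existence} provides a total Chern class
\[c\colon K(X)\longrightarrow 1+\bigoplus_{p>0}H^{p,p}_{\rm BC}(X,\Z)\]
which obeys the Whitney formula, commutes with pull-backs and extends Schweitzer's
class. It is the only one with these properties, and it lifts the classes of
\cite{AH}, \cite{Grivaux}, \cite{BSW} and \cite{Wu} (theorem \ref{unique}). The
Riemann-Roch formula without denominators holds for every closed embedding
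(theorem \ref{RR}). The first possibly nonzero class $c_p$ of a sheaf supported in
codimension $p$ is $(-1)^{p-1}(p-1)!$ times the class of its cycle (theorem
\ref{cycle}). The example of \S\ref{example} shows that these classes separate
sheaves whose topological and rational Deligne classes are the same.

The key is Berthomieu's multiplicative transgression \cite{Berthomieu}, which was
devised for the total Chern class on smooth $K$-theory (see \cite{Bunke} for
another construction of that class). By a theorem of Block \cite{Block}, a coherent
sheaf is represented by a smooth graded bundle with an antiholomorphic
superconnection. The Cheeger-Simons class of an ordinary connection on this bundle
is integral, but does not see the sheaf. The Chern character form of the
superconnection sees the sheaf, but has denominators. Multiplicative transgression
corrects the former by a unit of the ring of differential characters built from
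the latter, and all the denominators then fall on differential forms, where they
do no harm.

The computations of \S\ref{three} are of the kind used in \cite{BGS}, \cite{Qiang}
and \cite{BSW} for the Chern character in complex Bott-Chern cohomology; here they
are carried out for the transgression forms themselves. Descriptions of Deligne and
Bott-Chern cohomology by differential characters, related to the one in
\S\ref{characters}, can be found in \cite{HL} and \cite{Teh}. Uniqueness comes from
a general principle (theorem \ref{principle}): a natural identity between
characteristic classes which holds for vector bundles holds for coherent sheaves.
Its proof uses Grivaux's d\'evissage and the deformation to the normal cone. The
uniqueness theorem of \cite{Grivaux} is rational, and assumes additivity and
Riemann-Roch for embeddings; theorem \ref{principle} needs none of these
restrictions.

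The algebraic model for theorems \ref{RR} and \ref{cycle} is due to Jouanolou
\cite{Jouanolou} (see \cite{Fulton} \S15.3). Gillet's sheaf-theoretic method for
schemes \cite{Gillet} might offer another route to the existence of the
cohomology classes, though not to their representatives by differential
characters; we know no reference where this is carried out. Finally, no integral
Riemann-Roch formula is claimed here for maps other than embeddings.

\section{Multiplicative transgression for superconnections:}
\subsection{Differential characters:}
Let $M$ be a smooth manifold, let $\cA^\bullet$ be the sheaf of smooth complex
valued forms, and put $\Lambda=\cA^{\rm odd}(M)/d\cA^{\rm even}(M)$. The
differential characters of \cite{CS} with values in $\C/\Z$ are graded here by the
degree of their curvature:
\[\widehat H^{2p}(M)=\HH^{2p}\big(M,\ \Z\to\cA^0\to\dots\to\cA^{2p-1}\big).\]
Their direct sum $\widehat H(M)$ is a commutative ring, and the curvature
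$R\colon\widehat H(M)\to\cA^{\rm even}(M)$ is a ring morphism. There is an additive
map $\iota\colon\Lambda\to\widehat H(M)$ such that
\begin{equation}\label{iota}
R\circ\iota=d\qquad\text{and}\qquad\iota(\alpha)\,\chi=\iota(\alpha\wedge R\chi).
\end{equation}
A complex vector bundle with a connection $\nabla$, unitary or not, has a total
Chern class $\check c(\nabla)\in1+\bigoplus_{p>0}\widehat H^{2p}(M)$ (\cite{CS},
\cite{Berthomieu} \S4.3). It commutes with pull-backs, is multiplicative on direct
sums, and has curvature $C(\nabla)=\det(1+\frac i{2\pi}\nabla^2)$. If a connection
$\widetilde\nabla$ over $[0,1]\times M$ joins $\nabla_0$ to $\nabla_1$, then
\begin{equation}\label{anomaly}
\check c(\nabla_1)=\check c(\nabla_0)+\iota\Big(\int_{[0,1]}C(\widetilde\nabla)\Big).
\end{equation}

\subsection{Exponential of an odd degree form:}
As in \cite{Berthomieu}, let $\phi$ multiply the forms of degrees $2k-1$ and $2k$
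by $(-1)^{k-1}(k-1)!$ for $k\geq1$, and annihilate functions. It commutes with $d$
on odd degree forms.
\begin{definition}
For $\alpha\in\Lambda$, put
\[\psi(\alpha)=\sum_{k\geq1}\frac1{k!}\,\phi\alpha\wedge(d\phi\alpha)^{k-1}\in\Lambda
\qquad\text{and}\qquad\Exp(\alpha)=1+\iota\big(\psi(\alpha)\big)\in\widehat H(M).\]
\end{definition}
\begin{lemma}\label{exp}
$\Exp(\alpha+\beta)=\Exp(\alpha)\Exp(\beta)$, and $R\Exp(\alpha)=\exp(\phi\,d\alpha)$.
\end{lemma}
\begin{proof}
Since $\beta\wedge d\alpha-\alpha\wedge d\beta=d(\alpha\wedge\beta)$, the product
$\alpha\cdot\beta=\alpha\wedge d\beta$ makes $\Lambda$ a commutative nilpotent
$\C$-algebra without unit. By \eqref{iota}, $\iota$ is multiplicative. In the
algebra $\C\oplus\Lambda$ obtained by adding a unit, $1+\psi(\alpha)$ is the
exponential of $\phi\alpha$. This gives the first formula, and the second follows
from $R\circ\iota=d$.
\end{proof}
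The group law of $1+\Lambda$ is the modified addition
$\alpha+\beta+\alpha\wedge d\beta$ of \cite{Berthomieu} \S2.1.

\subsection{Total Chern class of a superconnection:}
Let $A$ be a superconnection \cite{Quillen} on a bundle $E=E^+\oplus E^-$ of finite
rank. Let $\kappa$ multiply the forms of degrees $2k-1$ and $2k$ by $(2\pi i)^{-k}$,
and put
\[\ch(A)=\kappa\Str e^{-A^2},\qquad C(A)=\exp\big(\phi\,\ch(A)\big).\]
For an ordinary connection, this agrees with the previous $C(\nabla)$ by Newton's
identities. For a smooth path $A_s$ of superconnections, the class
\[\tch(A_0,A_1)=-\kappa\int_0^1\Str\big(\dot A_s\,e^{-A_s^2}\big)\,ds\ \in\Lambda\]
depends only on the end points. It is additive for the concatenation of paths and
for direct sums, and $d\,\tch(A_0,A_1)=\ch(A_1)-\ch(A_0)$.

A connection $\nabla=\nabla^+\oplus\nabla^-$ on $E$ will be called even, and we set
$\check c(\nabla)=\check c(\nabla^+)\,\check c(\nabla^-)^{-1}$. The next lemma is the
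multiplicative transgression formula of \cite{Berthomieu} \S\S2.4 and 4.3. We
recall its proof.
\begin{lemma}\label{mult}
For even connections,
$\check c(\nabla_1)=\check c(\nabla_0)\Exp\big(\tch(\nabla_0,\nabla_1)\big)$.
\end{lemma}
\begin{proof}
By lemma \ref{exp}, we may suppose $E^-=0$. Take a path $\nabla_s$ and write
$\ch(\widetilde\nabla)=\ch(\nabla_s)+ds\wedge\beta_s$. Then
$\alpha_s=\int_0^s\beta_t\,dt$ represents $\tch(\nabla_0,\nabla_s)$, and
\[C(\widetilde\nabla)=C(\nabla_0)\wedge\exp(d\phi\alpha_s)\wedge(1+ds\wedge\phi\beta_s).\]
For a family $\gamma$ of odd forms, the derivative of $\gamma\wedge(d\gamma)^{k-1}$ is
\[k\,\dot\gamma\wedge(d\gamma)^{k-1}
-(k-1)\,d\big(\gamma\wedge\dot\gamma\wedge(d\gamma)^{k-2}\big).\]
Taking $\gamma=\phi\alpha_s$ and integrating gives
$\int_{[0,1]}C(\widetilde\nabla)=\psi(\alpha_1)\wedge C(\nabla_0)$ in $\Lambda$.
Now use \eqref{anomaly} and \eqref{iota}.
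\end{proof}
\begin{definition}
The total Chern class of a superconnection $A$ is
\[\check c(A)=\check c(\nabla)\Exp\big(\tch(\nabla,A)\big)\ \in\widehat H(M),\]
where $\nabla$ is any even connection on $E$.
\end{definition}
\begin{proposition}\label{super}
$\check c(A)$ is independent of $\nabla$. It commutes with pull-backs, is
multiplicative on direct sums, and has curvature $C(A)$. For two superconnections
on $E$,
\begin{equation}\label{supertrans}
\check c(A_1)=\check c(A_0)\Exp\big(\tch(A_0,A_1)\big).
\end{equation}
\end{proposition}
\begin{proof}
Independence of $\nabla$ follows from lemmas \ref{exp} and \ref{mult} and the
additivity of $\tch$ for concatenation. The other statements follow from lemma
\ref{exp} and the listed properties of $\check c(\nabla)$ and $\tch$.
\end{proof}

\section{Integral Bott-Chern cohomology:}
\subsection{Relation with differential characters:}\label{characters}
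Let $X$ be a complex manifold, not necessarily compact. Consider the complex
\[\cB(p)=\big[\,\Z\to\cO\oplus\overline\cO\to\Omega^1\oplus\overline\Omega{}^1\to\dots
\to\Omega^{p-1}\oplus\overline\Omega{}^{p-1}\big],\]
with $\Z$ in degree $0$ and the diagonal as first arrow. It is the complex of
\cite{Schweitzer} and \cite{Wu}, after removing the factor $(2\pi i)^p$ and a sign
on the antiholomorphic half. Put
\[\cH^p(X)=H^{p,p}_{\rm BC}(X,\Z)=\HH^{2p}\big(X,\cB(p)\big),\qquad
\cH(X)=\bigoplus_p\cH^p(X).\]
Forgetting the antiholomorphic half maps $\cH^p(X)$ to the Deligne group
$H^{2p}_{\mathcal D}(X,\Z(p))$, compatibly with products, pull-backs and Gysin
morphisms. So every formula proved below in $\cH$ also holds in integral Deligne
cohomology.

Recall how products are obtained. Given a sheaf of commutative differential graded
$\C$-algebras $\mathcal D$ with a multiplicative filtration by subcomplexes $G^p$,
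the complexes $\Cone(\Z\oplus G^p\to\mathcal D)[-1]$ carry Beilinson's product,
which is natural in $(\mathcal D,G)$ (\cite{EV} \S3). The pair $(\cA,\cA^{\geq2p})$
gives the ring $\widehat H(X)$. If $F^p=\bigoplus_{a\geq p}\cA^{a,b}$ is the Hodge
filtration, the pair $(\cA\times\cA,F^p\times\overline F{}^p)$ gives the ring
$\cH(X)$. (Beilinson's product has several versions, related by homotopies with
values in $\mathcal D$. The version used on each of the two halves is therefore
immaterial.)

Let $\widehat H^{p,p}(X)\subset\widehat H^{2p}(X)$ consist of the characters whose
curvature has type $(p,p)$. Write $\cA^=(X)=\bigoplus_p\cA^{p,p}(X)$.
\begin{proposition}\label{quotient}
There is a natural surjective ring morphism
\[\rho\colon\bigoplus_p\widehat H^{p,p}(X)\longrightarrow\cH(X),\]
whose kernel is $\iota\big(\partial\cA^=(X)\big)$.
\end{proposition}
\begin{proof}
The case $p=0$ is trivial. For $p\geq1$, put $G^p=F^p\cap\overline F{}^p$ and
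$\mathcal M(p)=[\Z\to\cA/G^p]$. This complex maps onto
$[\Z\to\cA/\cA^{\geq2p}]$, and the kernel $(\cA^{\geq2p}/G^p)[-1]$ starts in degree
$2p+1$. Hence $\HH^{2p}(X,\mathcal M(p))$ is the kernel of the connecting map, which
up to sign is the curvature modulo $\cA^{p,p}(X)$. This kernel is
$\widehat H^{p,p}(X)$.

By Dolbeault's lemma, $\cB(p)$ is quasi-isomorphic to
$[\Z\to\cA/F^p\oplus\cA/\overline F{}^p]$. The diagonal maps $\mathcal M(p)$ to this
complex, and this defines $\rho$. Both maps from $\mathcal M(p)$ come from morphisms
of filtered algebras with source $(\cA,G)$, so $\rho$ is multiplicative.

Now use the exact sequence
\[0\to\cA/G^p\to\cA/F^p\oplus\cA/\overline F{}^p\to\cA/(F^p+\overline F{}^p)\to0.\]
The last complex vanishes in degrees $>2p-2$, and is $\cA^{p-1,p-1}$ in degree
$2p-2$. So $\rho$ is onto, and its kernel is the image of $\cA^{p-1,p-1}(X)$ by the
connecting map. A form $u$ of type $(p-1,p-1)$ lifts to $(u,0)$, whose differential
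$(\db u,0)$ is the diagonal image of $\db u$. Thus $u$ is sent to
$\pm\iota(\db u)=\mp\iota(\partial u)$.
\end{proof}
Let $\Lambda_0$ be the image of $\partial\cA^=(X)$ in $\Lambda$. It is stable under
$\phi$ and $\kappa$.
\begin{lemma}\label{negligible}
If $\alpha\in\Lambda_0$, then $\Exp(\alpha)\in\bigoplus_p\widehat H^{p,p}(X)$ and
$\rho(\Exp(\alpha))=1$.
\end{lemma}
\begin{proof}
Write $\phi\alpha=\partial u$ with $u\in\cA^=(X)$. The form
$d\phi\alpha=\db\partial u$ lies in $\cA^=(X)$ and is $\partial$-closed, so that
$\psi(\alpha)=\partial\sum_{k\geq1}\frac1{k!}\,u\wedge(\db\partial u)^{k-1}$.
\end{proof}
Let $L$ be a holomorphic line bundle with Chern connection $\nabla$, transition
functions $g$, and local metric weights $h$ satisfying
$\delta\log h=\log g+\overline{\log g}$, where $\delta$ is the \v Cech differential.
With the usual sign conventions, $\check c_1(\nabla)$ is given by the cocycle
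$\frac1{2\pi i}(\delta\log g,\log g,\partial\log h)$. In the holomorphic half, the
term $\partial\log h\in F^1$ disappears. In the other half, subtracting the
coboundary of $\log h$ replaces $(\log g,\partial\log h)$ by
$(-\overline{\log g},-\db\log h)$, and $\db\log h\in\overline F{}^1$ disappears. What
remains is the cocycle defining Schweitzer's first Chern class:
\begin{equation}\label{line}
\rho\big(\check c_1(\nabla)\big)=c_1(L)\in\cH^1(X).
\end{equation}

\subsection{Gysin morphisms:}\label{gysin}
We use the following results of Wu (\cite{Wu} theorem 1, axioms A and B) on
compact complex manifolds.
\begin{enumerate}
\item[(W1)] Holomorphic maps $f$ have functorial Gysin morphisms $f_*$ on $\cH$, and
$f_*(a\cdot f^*b)=f_*a\cdot b$. They are defined by the direct image of currents, so
they lift the topological Gysin morphisms and commute with restriction to open
subsets of the target.
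\item[(W2)] $c_1\colon{\rm Pic}(X)\to\cH^1(X)$ is a natural group morphism. For a
bundle $V$ of rank $r$, $\cH(\PP(V))$ is a free $\cH(X)$-module with basis
$1,\xi,\dots,\xi^{r-1}$, where $\xi=c_1(\cO(1))$. The resulting Chern classes of
vector bundles obey the Whitney formula.
\item[(W3)] If two closed submanifolds $i\colon Z\to X$ and $j\colon Y\to X$ meet
transversally, and $i'$, $j'$ are the embeddings of $Y\cap Z$ in $Y$ and in $Z$,
then $j^*i_*=i'_*j'^*$.
\end{enumerate}
For a holomorphic bundle $N$ of rank $r\geq1$ on $Z$, let
$\pi\colon P=\PP(N\oplus1)\to Z$ be the bundle of lines, $s\colon Z\to P$ the zero
section, and $Q=\pi^*(N\oplus1)/\cO(-1)$. Then $s^*Q=N$, and $s(Z)$ is the
transversal zero locus of the section of $Q$ induced by $(0,1)$. A modification will
mean a bimeromorphic holomorphic map between compact manifolds.
\begin{lemma}\label{classes}
Pull-back by a modification is injective on $\cH$. With the above notation,
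$s_*1=c_r(Q)$. For a smooth hypersurface $i\colon D\to X$, one has
$i_*1=c_1(\cO(D))$.
\end{lemma}
\begin{proof}
For a modification $\sigma$, one has $\sigma_*1=1$ in $\cH^0=H^0(\,\cdot\,,\Z)$, and
so $\sigma_*\sigma^*={\rm Id}$.

Write $s_*1-c_r(Q)=\sum_{k=0}^r\pi^*a_k\,\xi^k$. The locally constant integer $a_r$
vanishes, because both classes have degree one on the fibres of $\pi$. Both classes
restrict to zero on $\PP(N)$, since $\PP(N)$ misses $s(Z)$ and $Q$ has a nowhere
vanishing section there. By (W2) for $\PP(N)$, the other $a_k$ vanish too.

Finally take $Z=X$ and $N=\cO(D)$. The graph of the canonical section of $N$ meets
$s(X)$ transversally along $D$, and $Q$ restricts to $N$ on it. Apply (W3).
\end{proof}

\section{Chern classes of coherent sheaves:}
\subsection{Cohesive modules:}
A cohesive module $\cE=(E,A'')$ on a complex manifold $X$ is a $\Z$-graded smooth
bundle $E$ of finite rank, with an operator
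\[A''=v_0+\nabla''+v_2+v_3+\cdots\qquad\text{such that}\qquad(A'')^2=0.\]
Here $\nabla''$ is a $(0,1)$-connection preserving the grading, and
$v_j\in\cA^{0,j}(X,\End^{1-j}E)$. We use two results of Block \cite{Block}, in the
form given in \cite{BSW} chapters 5 and 6.
\begin{enumerate}
\item[(B1)] Locally, $\cE$ is isomorphic to a complex of holomorphic vector bundles
with differential $v_0$. So $v_0$ is fibrewise exact on any open set where the
complex of sheaves $(\cA^{0,\bullet}(E),A'')$ is exact.
\item[(B2)] If $X$ is compact, $\cE\mapsto(\cA^{0,\bullet}(E),A'')$ is an equivalence
of triangulated categories from the homotopy category of cohesive modules to
$D^b_{\rm coh}(X)$. It takes pull-backs to derived pull-backs. The cone of a closed
morphism $\cE\to\cF$ of degree zero is $E[1]\oplus F$, with a triangular operator
whose diagonal terms are those of $\cE[1]$ and $\cF$.
\end{enumerate}

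Let $h$ be a hermitian metric on $E$ for which the grading is orthogonal. On the
superalgebra $\cA^\bullet(X,\End E)$, let $*$ be the antilinear involution with
$(xy)^*=y^*x^*$ which is the adjoint on $\End E$ and sends a $1$-form $\theta$ to
$-\overline\theta$. In a local graded unitary frame,
\begin{equation}\label{star}
(\db x)^*=(-1)^{|x|+1}\,\partial(x^*),
\end{equation}
where $|x|$ is the total parity. If $A''=\db+a$ in such a frame, put
$A'=\partial+a^*$. By \eqref{star}, $A'$ is independent of the frame, and
$(A')^2=(\db a+a^2)^*=0$. The superconnection $A=A''+A'$ therefore has curvature
$A^2=[A'',A']$, which commutes with both $A''$ and $A'$.

Give weight $l-k+j$ to $\cA^{k,l}(X,\End^jE)$. Then $A''$ has weight $1$ and $A'$ has
weight $-1$, so that $A^2$ has weight $0$. As the supertrace only sees $j=0$,
\begin{equation}\label{type}
\Str\big(\nu\,e^{-A^2}\big)\in\cA^=(X)\qquad\text{for any section $\nu$ of $\End^0E$.}
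\end{equation}
In particular $C(A)\in\cA^=(X)$, and the following makes sense.
\begin{definition}
$c(\cE,h)=\rho\big(\check c(A)\big)\in\cH(X)$.
\end{definition}

\subsection{Three transgression computations:}\label{three}
\begin{lemma}\label{double}
Let $A''_s$ be a smooth family of cohesive structures on $(E,h)$. Suppose that
$\dot A''_s=[\nu,A''_s]$ for a self-adjoint section $\nu$ of $\End^0E$, and put
$u_s=\Str(\nu\,e^{-A_s^2})\in\cA^=(X)$. Then
\[\Str\big(\dot A_s\,e^{-A_s^2}\big)=(\partial-\db)u_s=2\,\partial u_s-du_s.\]
\end{lemma}
\begin{proof}
By \eqref{star}, the adjoint of $[\nu,A''_s]=-\db\nu+[\nu,a]$ is $[A'_s,\nu]$. Hence
$\dot A_s=[A'_s-A''_s,\nu]$. It remains to use that $A'_s$ and $A''_s$ commute with
$A_s^2$, and that $\Str[A'_s,x]=\partial\Str x$ and $\Str[A''_s,x]=\db\Str x$.
\end{proof}
\begin{proposition}\label{main}
On any complex manifold $X$:
\begin{enumerate}
\item[(i)] $c(\cE,h)$ is independent of $h$ (it will be denoted by $c(\cE)$).
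\item[(ii)] If $E=E_1\oplus E_2$ and $A''=(A''_1\oplus A''_2)+w$, where $w$ is a form
with values in ${\rm Hom}(E_1,E_2)$, then $c(\cE)=c(\cE_1)\,c(\cE_2)$.
\item[(iii)] If $v_0$ is fibrewise exact, then $c(\cE)=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{supertrans} and lemma \ref{negligible}, it is enough in each case to show
that a suitable class $\tch$ lies in $\Lambda_0$.

(i) Any other metric is of the form $h_1=h(e^{2\nu}\cdot\,,\cdot)$, with $\nu$
self-adjoint of degree zero. The isometry $e^\nu\colon(E,h_1)\to(E,h)$ takes $A''$ to
$e^\nu A''e^{-\nu}$. Lemma \ref{double} applies to $A''_s=e^{s\nu}A''e^{-s\nu}$, and
gives $\tch(A_0,A_1)=-2\kappa\,\partial\int_0^1u_s\,ds\in\Lambda_0$.

(ii) Choose $h$ so that $E_1$ and $E_2$ are orthogonal, and let $\nu$ be the
projection on $E_2$. The operators $A''_{(t)}=(A''_1\oplus A''_2)+tw$ have square
zero, and $t\frac d{dt}A''_{(t)}=[\nu,A''_{(t)}]$. Put
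$u_t=\Str(\nu\,e^{-A_{(t)}^2})$. The form $u_0=\Str e^{-A_2^2}$ is closed and lies in
$\cA^=(X)$, so $\partial u_0=\db u_0=0$. Lemma \ref{double} with $s=\log t$ gives,
for $t>0$,
\[\Str\Big(\frac{dA_{(t)}}{dt}\,e^{-A_{(t)}^2}\Big)=(\partial-\db)\,\frac{u_t-u_0}t.\]
The quotient $(u_t-u_0)/t$ is smooth up to $t=0$. Hence
$\tch(A_1\oplus A_2,A)\in\Lambda_0$, and $\check c$ is multiplicative on direct sums.

(iii) By exactness, $v_0$ has locally constant rank in each degree. Choose a graded
complement to $\ker v_0$; it is mapped isomorphically onto $\ker v_0$ by $v_0$. Choose
$h$ so that these two subbundles are orthogonal and this isomorphism is an isometry.
Then $V=v_0+v_0^*$ satisfies $V^2=1$. By averaging an even connection with its
conjugate by $V$, we get an even connection $\nabla$ for which $V$ is parallel. As $V$
identifies $(E^+,\nabla^+)$ with $(E^-,\nabla^-)$, one has $\check c(\nabla)=1$. So we
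must prove that $\tch(\nabla,A)\in\Lambda_0$.

First, $(\nabla+tV)^2=\nabla^2+t^2$, and $\Str(Ve^{-\nabla^2})=0$ because $V$ exchanges
$E^+$ and $E^-$. Thus $\tch(\nabla,\nabla+tV)=0$ for all $t$.

Next let $\nu$ be multiplication by $k$ on $E^k$, and put
$A''_s=e^{s\nu}A''e^{-s\nu}$. Then $A_0=A$, and
\[A_s=e^sV+(\nabla''+\nabla')+\sum_{j\geq2}e^{(1-j)s}(v_j+v_j^*),\]
where $\nabla''+\nabla'$ is the unitary connection with $(0,1)$-part $\nabla''$.
Additivity of $\tch$ and lemma \ref{double} give, for every $s\geq0$,
\begin{equation}\label{limit}
\tch(\nabla,A)=\tch(\nabla+e^sV,A_s)+2\kappa\,\partial\int_0^su_t\,dt.
\end{equation}
Compute the first term on the right along the segment from $\nabla+e^sV$ to $A_s$.
Every superconnection on this segment has curvature equal to the scalar $e^{2s}$
plus terms of positive form degree. These terms are nilpotent, and polynomial in
$e^{\pm s}$ and in the parameter of the segment. So this first term, and $u_s$ as
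well, are equal to $\exp(-e^{2s})$ times a Laurent polynomial in $e^s$ whose
coefficients are fixed smooth forms. In particular, \eqref{limit} takes place in a
fixed finite dimensional subspace of $\Lambda$. Letting $s\to\infty$ in it gives
$\tch(\nabla,A)=2\kappa\,\partial\int_0^\infty u_t\,dt\in\Lambda_0$.
\end{proof}

\subsection{Construction of the classes:}
From now on $X$ is compact. The group $K(X)$ is also the Grothendieck group of
$D^b_{\rm coh}(X)$, and it is a ring for the derived tensor product. Derived
pull-backs and direct images on $K$ are denoted by $f^!$ and $f_!$.
\begin{theorem}\label{existence}
For every compact complex manifold $X$, there is a group morphism
\[c\colon K(X)\longrightarrow1+\bigoplus_{p>0}H^{p,p}_{\rm BC}(X,\Z)\]
which takes the class of a cohesive module $\cE$ to $c(\cE)$. Moreover:
\begin{enumerate}
\item[(a)] $c(f^!x)=f^*c(x)$ for every holomorphic map $f$ between compact manifolds;
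\item[(b)] on holomorphic vector bundles, $c$ is the class of \cite{Schweitzer} and
\cite{Wu};
\item[(c)] if $x$ is the class of a complex which is exact on an open set $U$, then
$c(x)$ restricts to $1$ in $\cH(U)$.
\end{enumerate}
\end{theorem}
This answers the question of \cite{Wu} and, by projection to Deligne cohomology,
that of \cite{Grivaux}.
\begin{proof}
By proposition \ref{main} (ii), the cone of $\cE\to\cF$ has class $c(\cE[1])\,c(\cF)$.
If the morphism is a homotopy equivalence, this class is $1$ by (B1) and proposition
\ref{main} (iii). The identity of $\cE$ gives $c(\cE[1])=c(\cE)^{-1}$. It follows that
$c(\cE)$ depends only on the isomorphism class of $\cE$ in the homotopy category, and
is multiplicative on distinguished triangles. By (B2), it defines a morphism on
$K(X)$.

The operator $A$, the character $\check c(A)$ and the map $\rho$ commute with
holomorphic pull-backs, whence (a). Statement (b) holds for line bundles by
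\eqref{line}. It follows in general from the Whitney formula on the flag bundle,
pull-back to which is injective by (W2). Statement (c) follows from (B1) and
proposition \ref{main} (iii) applied on $U$.
\end{proof}

\section{Reduction to vector bundles:}
\subsection{Deformation to the normal cone:}
\begin{definition}
An admissible theory is a contravariant functor $H$ from compact complex manifolds to
commutative rings, with functorial Gysin morphisms obeying the projection formula,
and with a natural group morphism $c_1\colon{\rm Pic}\to H$, such that:
\begin{itemize}
\item pull-backs by modifications and to projective bundles are injective;
\item $i_*1=c_1(\cO(D))$ for every smooth hypersurface $i\colon D\to X$.
\end{itemize}
\end{definition}
By \S\ref{gysin}, $\cH$ is admissible. So are rational and complex Bott-Chern
cohomology \cite{Wu}, integral and rational Deligne cohomology (\cite{Grivaux} \S2),
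and even singular cohomology.

Fix an admissible theory $H$ and an integer $m\geq1$. An \emph{operation} is a family
of maps $\theta\colon K(X)^m\to H(X)$ commuting with pull-backs. It need not be
additive.

Let $i\colon Z\to X$ be a closed embedding of codimension $r\geq1$ with normal bundle
$N$, and let $\pi$, $P$, $s$, $Q$ be as in \S\ref{gysin}. The Koszul resolution of
$s_*\cO_Z$ and the projection formula give
\begin{equation}\label{koszul}
s_!z=\lambda_{-1}(Q^\vee)\cdot\pi^!z\qquad\text{for }z\in K(Z),
\end{equation}
where $\lambda_{-1}(Q^\vee)=\sum_k(-1)^k\big[\bigwedge^kQ^\vee\big]$.
\begin{lemma}\label{deformation}
For any operation $\theta$, any $w\in K(X)^m$ and any $z\in K(Z)^m$,
\[\theta(w+i_!z)-\theta(w)=
i_*\pi_*\big(\theta(\pi^!i^!w+s_!z)-\theta(\pi^!i^!w)\big).\]
\end{lemma}
\begin{proof}
Let $W$ be the blow-up of $X\times\PP^1$ along $Z\times\{\infty\}$, with projection
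$q\colon W\to X$. The fibre of $W$ over $0\in\PP^1$ is a copy $k_0\colon X\to W$ of
$X$. The fibre over $\infty$ is the sum of the exceptional divisor $k\colon P\to W$
and of the strict transform $l\colon\widetilde X\to W$ of $X\times\{\infty\}$. The two
fibres are linearly equivalent, so
\begin{equation}\label{fibres}
k_{0*}1=k_*1+l_*1.
\end{equation}
The strict transform $j\colon Z\times\PP^1\to W$ misses $\widetilde X$, and meets
$k_0(X)$ and $P$ transversally, along $i(Z)$ and $s(Z)$. Put $y=j_!\,{\rm pr}_Z^!z$.
For a coherent sheaf $\cF$ on $Z$, local equations of $k_0(X)$ and of $P$ are nonzero
divisors on $j_*{\rm pr}_Z^*\cF$. Hence $k_0^!y=i_!z$, $k^!y=s_!z$ and $l^!y=0$.

Multiply \eqref{fibres} by $\theta(q^!w+y)-\theta(q^!w)$, which restricts to zero on
$\widetilde X$, and apply $q_*$. The lemma follows from the projection formula, since
$qk_0={\rm Id}$ and $qk=i\pi$.
\end{proof}

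\subsection{Operations are determined by vector bundles:}
Let $K_{\rm vb}(X)\subset K(X)$ be the subring generated by holomorphic vector
bundles. The following d\'evissage is Grivaux's \cite{Grivaux}.
\begin{lemma}\label{devissage}
Given finitely many elements $x\in K(X)$, there is a modification
$\sigma\colon X'\to X$ such that each $\sigma^!x$ is the sum of an element of
$K_{\rm vb}(X')$ and of finitely many classes $i_!z$, where $i\colon Z\to X'$ is a
smooth hypersurface and $z\in K(Z)$.
\end{lemma}
\begin{proof}
It is enough to treat finitely many coherent sheaves $\cF$. They are all locally free
outside a nowhere dense analytic set $T$. By flattening \cite{Hironaka} and resolution
of singularities \cite{Wlodarczyk}, there is a modification $\sigma$ with two
properties: each $\sigma^*\cF$ maps onto a vector bundle of its generic rank, and
$D=\sigma^{-1}(T)$ is a union of smooth hypersurfaces. The kernels of these surjections
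and the higher derived pull-backs of the $\cF$ are supported in $D$. By compactness, a
coherent sheaf supported in $D$ is annihilated by a finite product of ideals of
components of $D$. It therefore has a finite filtration whose quotients are sheaves on
these components.
\end{proof}
\begin{theorem}\label{principle}
An operation which vanishes on $K_{\rm vb}(X)^m$ for all $X$ is zero.
\end{theorem}
\begin{proof}
For a holomorphic submersion $g\colon Y\to X$ between compact manifolds, let
$K_g\subset K(Y)$ be the subgroup generated by the products $v\cdot g^!x$ with
$v\in K_{\rm vb}(Y)$ and $x\in K(X)$. We prove by induction on $\dim X$ that $\theta$
vanishes on $K_g^m$ for every such $g$, whatever the dimension of $Y$. The theorem is
the case $g={\rm Id}$. If $\dim X=0$, then $K_g=K_{\rm vb}(Y)$.

Let $y\in K_g^m$. It involves finitely many elements $x\in K(X)$, to which we apply
lemma \ref{devissage}. As $g$ is a submersion, $Y\times_XX'$ is smooth and is a
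modification of $Y$. Pull-back to it is injective on $H$, so we may replace $X$ and $Y$
by $X'$ and $Y\times_XX'$.

For a smooth hypersurface $i\colon Z\to X$, let $i'\colon Z'\to Y$ be its inverse image,
and $g_Z\colon Z'\to Z$ the induced submersion. Flat base change and the projection
formula give $v\cdot g^!i_!z_0=i'_!(i'^!v\cdot g_Z^!z_0)$ for $z_0\in K(Z)$. So $y$ is the
sum of an element $y_0\in K_{\rm vb}(Y)^m$ and of finitely many elements of $K_g^m$ of
the form $i'_!z$, with $z\in K_{g_Z}^m$.

Consider such a term, and any $w\in K_g^m$. Let $\pi$ and $s$ be associated with the
embedding $i'$. Since $gi'\pi=ig_Z\pi$, the element $\pi^!i'^!w$ lies in $K_{g_Z\pi}^m$.
By \eqref{koszul}, so does $s_!z$. The target $Z$ of the submersion $g_Z\pi$ has smaller
dimension than $X$, so $\theta$ vanishes on $K_{g_Z\pi}^m$. Lemma \ref{deformation} then
gives $\theta(w+i'_!z)=\theta(w)$. Removing the terms one at a time, we get
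$\theta(y)=\theta(y_0)=0$.
\end{proof}

\subsection{Uniqueness and products:}
For integers $m$ and $n$, let $T_{m,n}$ be the universal series with integer
coefficients which expresses the total Chern class of the product of two virtual
bundles of ranks $m$ and $n$ in terms of their Chern classes.
\begin{theorem}\label{unique}
For an admissible theory $H$, there is at most one family of group morphisms
$K(X)\to H(X)^\times$ which commutes with pull-backs and takes each line bundle $L$ to
$1+c_1(L)$. In particular, the class $c$ of theorem \ref{existence} and its image in
integral Deligne cohomology are unique. The class $c$ lifts the total Chern classes
given by \cite{AH}, \cite{Grivaux}, \cite{BSW} and \cite{Wu}.

Moreover, if $x,y\in K(X)$ have ranks $m$ and $n$, then in $\cH(X)$
\begin{equation}\label{tensor}
c(xy)=T_{m,n}\big(c(x),c(y)\big).
\end{equation}
\end{theorem}
\begin{proof}
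Two such families agree on $K_{\rm vb}$, as one sees on flag bundles. Their difference
is an operation, so it vanishes by theorem \ref{principle}. The classes of the four
papers cited have the stated properties (where only a Chern character is defined,
take $\exp\circ\,\phi$ of it), and so have the images of $c$ in the corresponding
theories. They therefore coincide.

The difference of the two sides of \eqref{tensor}, with the ranks taken on each
connected component, is an operation in two variables. It vanishes on $K_{\rm vb}^2$
by the splitting principle and the additivity of $c_1$. Apply theorem \ref{principle}
again.
\end{proof}

\section{Riemann-Roch without denominators:}
\subsection{Closed embeddings:}
Let $N$ be a holomorphic bundle of rank $r\geq1$, and let $x\in K(X)$ have rank $m$. By
\eqref{tensor} and the splitting principle, $c(x\cdot\lambda_{-1}(N^\vee))$ is a universal
series with integer coefficients in the Chern classes of $x$ and of $N$. This series
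reduces to $1$ when one Chern root of $N$ is set to zero. Hence
\begin{equation}\label{jouanolou}
c\big(x\cdot\lambda_{-1}(N^\vee)\big)=1+c_r(N)\,J_{r,m}\big(c(x),c(N)\big)
\end{equation}
for a universal series $J_{r,m}$ with integer coefficients, which is that of
\cite{Jouanolou} and \cite{Fulton} \S15.3. The Chern character of
$x\cdot\lambda_{-1}(N^\vee)$ starts with $m\,c_r(N)$, so the constant term of $J_{r,m}$ is
$(-1)^{r-1}(r-1)!\,m$.
\begin{theorem}\label{RR}
Let $i\colon Z\to X$ be a closed embedding of compact complex manifolds, of codimension
$r\geq1$ and with normal bundle $N$. For any $z\in K(Z)$ of rank $m$,
\[c(i_!z)=1+i_*J_{r,m}\big(c(z),c(N)\big)\qquad\text{in }\
\bigoplus_pH^{p,p}_{\rm BC}(X,\Z).\]
\end{theorem}
\begin{proof}
By \eqref{koszul}, \eqref{jouanolou}, lemma \ref{classes} and the projection formula,
\[c(s_!z)-1=s_*1\cdot J_{r,m}\big(\pi^*c(z),c(Q)\big)=s_*J_{r,m}\big(c(z),c(N)\big).\]
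Now apply lemma \ref{deformation} with $\theta=c$ and $w=0$, and use $\pi s={\rm Id}$.
\end{proof}
For $r=1$ and $z=[\cF]$ of rank $m$, this reads
$c(i_*\cF)=1+i_*J_{1,m}(c(\cF),c_1(N))$, which is the kind of expression sought in
\cite{Wu}.

\subsection{Chern classes and analytic cycles:}
An irreducible analytic subset $Z\subset X$ of codimension $p$ has a class
$[Z]\in\cH^p(X)$, given by its current of integration. It equals $f_*1$ for any
resolution $f\colon Z'\to Z\subset X$.
\begin{lemma}\label{purity}
If $S\subset X$ is a closed analytic subset of codimension $>k$, the restriction
$\cH^k(X)\to\cH^k(X\setminus S)$ is injective.
\end{lemma}
\begin{proof}
It is enough to show that $\HH^{2k}_S(X,\cB(k))=0$. The complex $\cB(k)$ is
quasi-isomorphic to
$\Cone\big(\Z\oplus\Omega^{\geq k}\oplus\overline\Omega{}^{\geq k}\to\C\oplus\C\big)[-1]$.
The groups $H^{2k}_S(X,\Z)$ and $H^{2k-1}_S(X,\C)$ vanish because $S$ has real codimension
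$>2k$. By \cite{Scheja}, $H^j_S(X,\Omega^l)=0$ for $j<\codim S$. If $j+l=2k$ and
$l\geq k$, then $j\leq k$; so $\HH^{2k}_S(X,\Omega^{\geq k})=0$. The antiholomorphic term
vanishes by conjugation.
\end{proof}
\begin{theorem}\label{cycle}
Let $\cF$ be a coherent sheaf on $X$ whose support has codimension at least $p\geq1$.
Let $Z_a$ be the components of codimension $p$ of this support, and $m_a$ the
multiplicity of $\cF$ along $Z_a$. Then $c_k(\cF)=0$ for $0<k<p$, and
\[c_p(\cF)=(-1)^{p-1}(p-1)!\,\sum_am_a[Z_a]\qquad\text{in }\ H^{p,p}_{\rm BC}(X,\Z).\]
\end{theorem}
\begin{proof}
The sheaf $\cF$ is annihilated by a finite product of ideals of irreducible components
of its support. By filtering it and using the Whitney formula, we are reduced to the
following statement. If $Z$ is reduced and irreducible of codimension $r\geq1$, and $\cG$
is a coherent $\cO_Z$-module of generic rank $m\geq0$, then $c_k(\cG)=0$ for $0<k<r$, and
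$c_r(\cG)=(-1)^{r-1}(r-1)!\,m\,[Z]$.

Take an embedded resolution $\sigma\colon X'\to X$ of $Z$ \cite{Wlodarczyk}. It is an
isomorphism over $U=X\setminus S$, where $S$ is a nowhere dense analytic subset of $Z$,
and the strict transform $i\colon Z'\to X'$ is smooth. The sheaf $\cG'=(\sigma i)^*\cG$ has
generic rank $m$, and the natural morphism $L\sigma^*\cG\to i_*\cG'$ is an isomorphism
over $\sigma^{-1}(U)$. By theorem \ref{existence} (a) and (c), the classes
$\sigma^*c(\cG)$ and $c(i_*\cG')$ have the same restriction to $\sigma^{-1}(U)\cong U$.

By theorem \ref{RR}, $c(i_*\cG')$ is $1+(-1)^{r-1}(r-1)!\,m\,i_*1$ up to terms of degree
$>r$. By (W1), $i_*1$ and $[Z]=\sigma_*i_*1$ have the same restriction to $U$. So the
required equalities hold on $U$. As $\codim S>r$, they hold on $X$ by lemma \ref{purity}.
\end{proof}

\subsection{An example:}\label{example}
Let $X$ be a generic complex torus of dimension $n\geq3$, and let $\mathcal I_t$ be the
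ideal sheaf of a point $t\in X$. It has no finite locally free resolution \cite{Voisin}.
Theorem \ref{cycle} and the Whitney formula give
\[c(\mathcal I_t)=1+(-1)^n(n-1)!\,[t].\]
The Deligne class of a zero-cycle of degree zero is its image by the Abel-Jacobi map
(\cite{EV} \S7), which here takes its values in ${\rm Alb}(X)=X$. The image of
$c_n(\mathcal I_t)-c_n(\mathcal I_0)$ in $H^{2n}_{\mathcal D}(X,\Z(n))$ is thus the point
$\pm(n-1)!\,t$.

If $t$ has finite order not dividing $(n-1)!$, then $\mathcal I_t$ and $\mathcal I_0$ have
the same Chern classes in $H^{\rm even}(X,\Z)$ and in rational Deligne cohomology, but
different ones in integral Deligne and Bott-Chern cohomology.

\end{document}
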